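\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{On the high homotopy groups of suspended classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $p$-primary homotopy groups of $\Sigma^mK(G,1)$ asymptotically, for every finite group $G$ on whose mod $p$ cohomology all the Milnor operations are non-zero, and for many infinite groups. Almost all cyclic summands have order $p$, their number is given by a closed formula, and the Hurewicz map identifies them with the primitive classes in loop space homology annihilated by the Steenrod algebra. For finite groups the condition on the Milnor operations is also necessary for this. For example, $\log_2|\pi_{n+1}(\Sigma\RP^\infty)|\sim 0.43406\ldots\cdot 2^n/n$. As applications we treat finitely generated abelian groups with a summand $\Z/p$, and the groups $\Sigma_3$, $A_4$ and $SL(\Z)$.
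\end{abstract}
\maketitle

\section{Introduction}

A classifying space $K(G,1)$ has a single homotopy group, but one suspension usually creates infinitely many. The groups $\pi_n(\Sigma^mK(G,1))$ include the homotopy groups of spheres, and they have been computed only in low degrees. Brown and Loday \cite{BL} expressed $\pi_3(\Sigma K(G,1))$ through the non-abelian tensor square. Mikhailov and Wu \cite{MW} computed $\pi_4$ and $\pi_5$ of $\Sigma K(A,1)$ for finitely generated abelian groups $A$. Their answers, such as $\pi_4(\Sigma\RP^\infty)=\Z/4$ and $\pi_5(\Sigma^2\RP^\infty)=\Z/8$, depend on delicate extension problems, and one might expect the answer to become steadily less regular as $n$ grows.

The purpose of this article is to show that, for a large class of groups, all but a vanishing proportion of $\pi_n$ has a simple description in every large degree. Let $\A$ be the mod $p$ Steenrod algebra and let $\kappa_p(z)$ be the reciprocal of its Poincar\'e series:
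$$
\kappa_2(z)=\prod_{i\geq1}(1-z^{2^i-1}),\qquad
\kappa_p(z)=\frac{\prod_{i\geq1}(1-z^{2p^i-2})}{\prod_{i\geq0}(1+z^{2p^i-1})}\quad(p\text{ odd}).
$$

\begin{theorem}[Corollary~\ref{abelian}]\label{intro1}
Let $A$ be a finitely generated abelian group with a direct summand $\Z/p$, and let $m\geq1$. Let $a$ be the rank of $A$, let $d$ be the $p$-rank of its torsion subgroup, and let $\zeta\in(0,1)$ be the root of
$$
z^{m-1}\left(\frac{(1+z)^a}{(1-z)^d}-1\right)=1 .
$$
Then, as $n\to\infty$,
$$
\pi_{n+1}(\Sigma^mK(A,1))_{(p)}\cong(\Z/p)^{N_n}\oplus E_n,\qquad N_n\sim\kappa_p(\zeta)\,\frac{\zeta^{-n}}{n},
$$
where $E_n$ has $o(N_n)$ generators. If $A$ is finite, then $\log|E_n|=o(N_n)$.
\end{theorem}

The elementary summand has a functorial description. For a connected space $Y$, let $S_n(Y)\subseteq H_n(\Omega\Sigma Y;\F_p)$ be the space of primitive classes annihilated by all Steenrod operations of positive degree. It is computed from the $\A$-coalgebra $H_*(Y;\F_p)$, since $H_*(\Omega\Sigma Y;\F_p)$ is a tensor algebra. The Hurewicz homomorphism is a natural map
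$$
h_n\colon \pi_{n+1}(\Sigma Y)_{(p)}\longrightarrow S_n(Y).
$$
Its rational analogue is an isomorphism, by Cartan--Serre and Milnor--Moore \cite{MM}. We determine when $h_n$ is asymptotically an isomorphism.

\begin{theorem}[Corollary~\ref{finite}]\label{intro2}
Let $G$ be a finite group of order divisible by $p$, let $m\geq1$, and put $Y=\Sigma^{m-1}K(G,1)$. Let $\zeta\in(0,1)$ be the root of $\sum_i\dim\tilde H_i(Y;\F_p)z^i=1$. The following are equivalent.
\begin{enumerate}
\item Every Milnor operation $Q_t$, $t\geq0$, is non-zero on $H^*(G;\F_p)$.
\item $\log|\ker h_n|=o(\zeta^{-n}/n)$.
\end{enumerate}
When they hold, also $\dim\coker h_n=o(\zeta^{-n}/n)$, and
$$
\log_p|\pi_{n+1}(\Sigma^mK(G,1))_{(p)}|\sim\dim S_n(Y)\sim\kappa_p(\zeta)\,\frac{\zeta^{-n}}{n}.
$$
\end{theorem}

For abelian $G$, condition (1) says exactly that $\Z/p$ is a direct summand. The stable homotopy groups of spheres do not appear in the answer, although they enter every step of the usual spectral sequences. The simplest example is $G=\Z/2$, $m=1$. Here the equation is $z/(1-z)=1$, so $\zeta=1/2$ and
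$$
\log_2|\pi_{n+1}(\Sigma\RP^\infty)|\sim\frac12\cdot\frac78\cdot\frac{127}{128}\cdot\frac{32767}{32768}\cdots\frac{2^n}{n}.
$$

Asymptotic formulae for rational homotopy groups were proved by F\'elix, Halperin and Thomas \cite{FHT}, who asked whether torsion has similar regularity. Exponential growth of torsion was established for many suspensions by Huang and Wu \cite{HW} and Boyde \cite{Bo}. The closest results to ours are the following two. Boyde and Huang \cite{BH} give lower bounds in every large degree; for $\Sigma K(\Z/p,1)$, $p$ odd, their bound has exponential base $1.32\ldots$, where the true base is $2$. Burklund and Senger \cite[Appendix A]{Bu} bound the rank from above by loop space homology, up to a factor $\exp O(\log^3n)$. Together with a theorem of Iriye \cite{Ir}, this determines the radius of convergence of the series of ranks. We know of no published asymptotic formula with an explicit constant for exponentially growing torsion homotopy groups.

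The proof has three steps.
\begin{enumerate}
\item[1)] The Goodwillie tower bounds $\pi_n(\Omega\Sigma Y)$, up to a negligible error, by the stable homotopy of Lie summands $B_j$ of the smash powers $Y^{\wedge j}$.
\item[2)] The cohomology of $B_j$ is almost free over each finite sub-Hopf algebra of $\A$. So $B_j$ is close to an Eilenberg--Mac Lane spectrum.
\item[3)] Samelson products realize almost all of the resulting classes unstably.
\end{enumerate}
The use of Lie idempotents and Samelson products to find stable classes in $\pi_*(\Omega\Sigma Y)$ comes from the work of Wu and Selick--Wu; see \cite{SW,HW}. The Lie summands come from a theorem of Bryant and Schocker \cite{BS}, and their size is estimated in the spirit of \cite{BLT}. Step 2) adapts an argument for tensor powers of faithful modules over finite groups \cite{BeS}. Its topological models are Thom's computation of unoriented bordism and J.~Smith's construction of finite complexes from smash powers \cite[Appendix C]{Ra}.

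The results are asymptotic: they give no rate of convergence and determine no individual group. They also give no formula when some $Q_t$ vanishes, as for $G=\Z$ or $\Z/p^2$.

The article is organized as follows. Section 2 contains the counting lemmas and step 1). Step 2) is Section 3. In Section 4 we carry out step 3), prove both theorems and give applications. Section 5 concerns $SL(\Z)$.

\section{The Goodwillie Layers and the Lie Idempotents}

\subsection{Conventions}
Homology has coefficients in $\F_p$ unless others are shown. From now on spectra are $p$-completed and homotopy groups are tensored with $\Z_p$. This changes none of the quantities above. Throughout, $Y$ is a pointed connected CW complex satisfying:
\begin{enumerate}
\item[$(*)$] each $H_i(Y;\Z)$ is finitely generated, $V=\tilde H_*(Y)$ is non-zero in two consecutive degrees, and the Poincar\'e series $f(z)$ of $V$ converges for $|z|<1$.
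\end{enumerate}
There is a unique $\zeta\in(0,1)$ with $f(\zeta)=1$. Put $\mu=\zeta f'(\zeta)$.

For a finitely generated $\Z_p$-module $M$, let $d(M)$ be its minimal number of generators and $\ell(M)$ its length. We write $\|M\|$ for either of two measures of size:
\begin{enumerate}
\item[(a)] $\|M\|=\ell(M/p^2M)=d(M)+d(pM)$;
\item[(b)] $\|M\|=\ell(M)$, used only when some $p^e$, $e\geq1$, annihilates $\tilde H_*(Y;\Z_p)$.
\end{enumerate}
Both $d$ and $\|\cdot\|$ are subadditive on extensions and do not increase on passing to subquotients.

Put $\sigma(z)=1+\sum_{i>0}\ell(\pi_i^s)z^i$. This series converges for $|z|<1$, because $\log\ell(\pi_i^s)\leq O(\log^3i)$ by \cite[Section 1]{Bu}. We write $u\preceq v$ for coefficientwise inequality of series, and $u_n$ or $[z^n]u$ for the $n$th coefficient.

\begin{lemma}\label{cells}
Let $R$ be a bounded below spectrum of finite type whose homology has Poincar\'e series $r$. Then
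$$
\sum_n d(\pi_nR)z^n\preceq\sigma r,\qquad \sum_n\|\pi_nR\|z^n\preceq b\,\sigma r .
$$
Here $b=2$ in case \textup{(a)}, and in case \textup{(b)} $b\geq 1$ is any integer with $p^bH_*(R;\Z_p)=0$.
\end{lemma}
\begin{proof}
Use the Atiyah--Hirzebruch spectral sequence. For $i>0$ the group $H_s(R;\pi_i^s)$ has length at most $r_s\ell(\pi_i^s)$, and $H_s(R;\Z_p)$ has at most $r_s$ generators.
\end{proof}

\subsection{Counting}
For a series $u$ put
$$
\langle u\rangle=\limsup_{n\to\infty}\,n\zeta^n|u_n|,
$$
and call $u$ \emph{negligible} if $\langle u\rangle=0$. A series with radius of convergence greater than $\zeta$ is negligible. A sequence is \emph{exponentially small} if it is $O(\rho^n)$ for some $\rho<\zeta^{-1}$. Put
$$
\Lambda=\sum_{j\geq1}\frac{f^j}{j},\qquad j_0=j_0(n)=\frac{3n}{5\mu},\qquad
\mathcal J=\{\,j\ |\ \text{the $p$-part of $j$ exceeds }j^{1/4}\}.
$$

\begin{lemma}\label{count}
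Let $g$ be a Laurent series converging for $0<|z|<1$, with finitely many negative powers.
\begin{enumerate}
\item $n\zeta^n\Lambda_n\to1$.
\item If $n\zeta^nu_n\to c$, then $n\zeta^n(gu)_n\to c\,g(\zeta)$. If $g\succeq0$, then $\langle gu\rangle\leq g(\zeta)\langle u\rangle$.
\item If $g\succeq0$, then $\sum_{j<j_0}[z^n](gf^j)$ is exponentially small.
\item The following series are negligible:
\begin{enumerate}
\item[(i)] $\sum_jc_jf^j/j$, if $c_j\to0$;
\item[(ii)] $\sum_j(1+\log j)y_j$, if $0\preceq y_j\preceq f^j$ and $y_j(\zeta)=O(j^{-4})$;
\item[(iii)] $\sum_{j\in\mathcal J}(1+\log j)f^j/j$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $z\Lambda'=zf'/(1-f)$. Since $f$ has two consecutive non-zero coefficients, the only pole in $|z|\leq\zeta$ is at $\zeta$. The principal part there is $\zeta/(\zeta-z)$.

(2) Apply dominated convergence to
$$
n\zeta^n(gu)_n=\sum_ig_i\zeta^i\cdot\frac{n}{n-i}\cdot(n-i)\zeta^{n-i}u_{n-i},
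$$
using $n/(n-i)\leq|i|+1$ for $i<n$. The finitely many terms with $i\geq n$ tend to zero.

(3) For $\zeta<z<1$ the sum is at most $j_0\,g(z)\bigl(z^{-1}f(z)^{3/(5\mu)}\bigr)^n$. The expression in brackets equals $\zeta^{-1}$ at $z=\zeta$, where its logarithmic derivative with respect to $\log z$ is $-2/5$. Take $z$ slightly larger than $\zeta$.

(4) Each $f^j$ is negligible, so (i) follows from (1). In (ii), the terms with $j<j_0$ are covered by (3). The others contribute $O(n^{-3}\log n)$ to $\zeta^n$ times the $n$th coefficient.

For (iii), note that $\zeta^n[z^n]f^j$ is the probability that a sum of $j$ independent variables, each with generating function $f(\zeta z)$, equals $n$. These variables are positive and non-constant, with mean $\mu$ and an exponential moment. The probability vanishes for $j>n$. By Bernstein's inequality it is $O(\exp(-cn^{1/5}))$, for some $c>0$, when $j\leq n$ and $|j-n/\mu|>n^{3/5}$. By the local limit theorem it is always $O(j^{-1/2})$. (See \cite[Chapters III and VII]{Pe}.) The interval $|j-n/\mu|\leq n^{3/5}$ contains $O(n^{3/5-1/4})$ elements of $\mathcal J$. So $n\zeta^n$ times the $n$th coefficient in (iii) is $O(n^{-3/20}\log n)$.
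\end{proof}

\subsection{The layers of $\Omega\Sigma$}
Let $\Sigma_j$ act on $V^{\otimes j}$ with the usual signs. Let $\beta_j\in\Z\Sigma_j$ be the element which acts by
$$
v_1\otimes\cdots\otimes v_j\longmapsto[\cdots[v_1,v_2],\ldots,v_j].
$$
Then $\beta_j^2=j\beta_j$. The Lie module $\Lie(j)$ is the right ideal generated by $\beta_j$. We take it over $\F_p$ unless $\Z$ is indicated.

We recall the following from \cite{Go,Jo,AK}. For a connected pointed space $Z$, the Goodwillie tower of $\Omega\Sigma$ converges at $Z$. Its $j$th layer is $\Omega^\infty W_j(Z)$, where
$$
W_j(Z)=(C_j\wedge Z^{\wedge j})_{h\Sigma_j},
$$
$C_j$ is a wedge of zero-spheres, and $H_0(C_j;\Z)=\Lie_\Z(j)$. The map to the first layer is the stabilization $E$. Hence, for $n\geq3$,
\begin{equation}\label{tower}
\|\pi_n\Omega\Sigma Z\|\leq\sum_{j\geq1}\|\pi_nW_j(Z)\|,
\end{equation}
\begin{equation}\label{coker}
d\bigl(\coker(E\colon\pi_n\Omega\Sigma Z\to\pi_n^sZ)\bigr)\leq\sum_{j\geq2}d(\pi_{n-1}W_j(Z)).
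\end{equation}
Moreover
\begin{equation}\label{hom}
H_*(W_j(Z))\cong H_*(\Sigma_j;\Lie(j)\otimes\tilde H_*(Z)^{\otimes j}).
\end{equation}
Let $w_j^Z$ be the Poincar\'e series of (\ref{hom}), and $f_Z$ that of $\tilde H_*(Z)$. Let $\lambda_j^Z$ count, by degree, the Lyndon words of length $j$ in a basis of $\tilde H_*(Z)$. We omit the superscript when $Z=Y$. Put
$$
\delta_j(z)=\sum_{i|j,\ i\geq2}\lambda_{j/i}(z^i).
$$
Counting words up to rotation gives
\begin{equation}\label{lyndon}
\lambda_j\preceq f^j/j\preceq\lambda_j+\delta_j .
\end{equation}\begin{lemma}\label{layers}
Let $Z$ have homology of finite type.
\begin{enumerate}
\item For $0<z<1$ we have $w_j^Z(z)\leq j^{c+1}f_Z(z)^j$, where $c=\log_2\frac{2}{1-z}$.
\item We have $w_j=\lambda_j+\epsilon_j$ with $\epsilon_j\succeq0$. There are $z_1>\zeta$ and $\vartheta<1$ such that $\epsilon_j(z_1)$ and $\delta_j(z_1)$ are $O(\vartheta^j)$.
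\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{hom}) we may replace $Z$ by a wedge of spheres. The Hilton--Milnor theorem then splits the layers \cite{AK,BrH}:
$$
W_j(Z)\simeq\bigvee_{i|j}\ \bigvee_w W_i(S^{|w|}),
$$
where $w$ runs over the Lyndon words of length $j/i$ and $|w|$ is the degree. The terms with $i=1$ contribute $\lambda_j^Z$.

By Arone and Mahowald \cite[Sections 3 and 4]{AM}, $H_*W_i(S^s)$ is zero unless $i=p^a$ or $2p^a$. When non-zero it has, up to a shift, a basis of completely inadmissible words of length $a$ in the Dyer--Lashof operations. For each of the at most $2^a$ choices of Bocksteins, all words are obtained from a smallest one by increasing the $a$ indices. Each increase raises the degree. Since $W_i(S^s)$ is $(is-1)$-connected, the value of its Poincar\'e series at $z$ is at most $z^{is}(2/(1-z))^a\leq i^cz^{is}$. Therefore
$$
w_j^Z(z)-\lambda_j^Z(z)\leq\sum_{i|j,\ i\geq2}i^cf_Z(z^i)^{j/i}.
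$$
Part (1) follows because $f_Z(z^i)\leq f_Z(z)^i$.

For $Z=Y$ the same sum bounds $\delta_j(z)$. Choose $z_1$ with $z_1^2<\zeta<z_1$. Then $f(z_1^2)<1$, and for $i\geq2$
$$
f(z_1^i)^{j/i}\leq\bigl(z_1^{i-2}f(z_1^2)\bigr)^{j/i}\leq\max\bigl(z_1,f(z_1^2)^{1/2}\bigr)^j .
$$
This proves (2).
\end{proof}

\subsection{Lie idempotents}
When $p$ divides $j$, the module $\Lie(j)$ is not projective. Such weights account for a positive proportion of the answer, so they cannot be discarded. We use the following theorem, in which $L^j$ denotes the $j$th Lie power.

\begin{theorem}[{\cite[Theorem 4.4]{BS}}]\label{decomp}
Let $U$ be a finite-dimensional module for a group over a field of characteristic $p$, and let $k$ be prime to $p$. For $m\geq0$ there are submodules $D_{p^mk}\subseteq L^{p^mk}(U)$, each a direct summand of $U^{\otimes p^mk}$, such that
$$
L^{p^mk}(U)=\bigoplus_{i=0}^mL^{p^i}(D_{p^{m-i}k}).
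$$
\end{theorem}

\begin{prop}\label{idem}
There are idempotents $e_j\in\Lie(j)\subseteq\F_p\Sigma_j$ with the following property. If $b_j$ is the Poincar\'e series of $e_jV^{\otimes j}$, then $b_j\preceq w_j$ and
$$
\sum_j(1+\log j)(w_j-b_j)
$$
is negligible. In particular, $n\zeta^n[z^n]\sum_jb_j\to1$.
\end{prop}
\begin{proof}
For $j\in\mathcal J$ take $e_j=0$. These terms are negligible by (\ref{lyndon}), Lemma~\ref{layers}(2) and Lemma~\ref{count}(4)(iii).

For $j\notin\mathcal J$ write $\Lie(j)=P\oplus N$, where $P$ is projective and $N$ has no projective summand. Since $P$ is also injective, $P=e_j\F_p\Sigma_j$ for an idempotent $e_j\in P$. Let $l_j$ and $n_j$ be the Poincar\'e series of $\Lie(j)\otimes_{\Sigma_j}V^{\otimes j}$ and $N\otimes_{\Sigma_j}V^{\otimes j}$. Then $l_j=b_j+n_j$. We have $l_j\preceq w_j$ by (\ref{hom}), and $l_j\preceq f^j$ because $\Lie(j)$ is cyclic. Also $l_j\succeq\lambda_j$, since the standard bracketings of Lyndon words are independent in $V^{\otimes j}$. Thus
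$$
0\preceq w_j-b_j\preceq\epsilon_j+n_j,
$$
and it remains to bound $n_j$.

Write $j=p^mk$ with $p\nmid k$, and put $r_i=j/p^i$. Apply Theorem~\ref{decomp} to the natural module of $GL_j(\overline\F_p)$ and take the weight space of weight $(1,\ldots,1)$. The term $i=0$ gives a projective $\Sigma_j$-module. The module $D_{r_i}$ is a summand of $L^{r_i}$, so the term $i\geq1$ gives a quotient of the module induced from the outer tensor product of $p^i$ copies of $\Lie(r_i)$. The module $N\otimes\overline\F_p$ has no projective summand. By the Krull--Schmidt theorem it is a summand of the sum of the terms with $i\geq1$. Hence
$$
n_j\preceq\sum_{i=1}^ml_{r_i}^{\,p^i}\preceq\sum_{i=1}^mf^{j-2r_i}\,l_{r_i}^2 .
$$
From $l_r\preceq f^r$ and $l_r\preceq f^r/r+\epsilon_r$ we get $l_r^2\preceq f^{2r}/r^2+2f^r\epsilon_r$. Since $r_i\geq j^{3/4}$ and $n_j\preceq f^j$, it follows that
$$
n_j\preceq(\log_2j)\,j^{-3/2}f^j+y_j,
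$$
where $y_j$ is the coefficientwise minimum of $f^j$ and $2\sum_if^{j-r_i}\epsilon_{r_i}$. By Lemma~\ref{layers}(2), $y_j(\zeta)=O(\vartheta^{j^{3/4}}\log j)$. Now apply (i) and (ii) of Lemma~\ref{count}(4).

The last assertion follows from (\ref{lyndon}), Lemma~\ref{layers}(2) and Lemma~\ref{count}(1).
\end{proof}

Lift $e_j$ to an idempotent $\tilde e_j\in\Z_p\Sigma_j$, and let $B_j$ be the corresponding retract of $\Sigma^\infty Y^{\wedge j}$. Its homology is $e_jV^{\otimes j}$.

\begin{prop}\label{upper}
We have $\|\pi_n\Omega\Sigma Y\|\leq\sum_j\|\pi_nB_j\|+o(\zeta^{-n}/n)$.
\end{prop}
\begin{proof}
Choose an element of $\pi_0C_j$ reducing to $e_j$. It gives a map $B_j\to\Sigma^\infty Y^{\wedge j}\to W_j(Y)$. On homology this is the inclusion of the summand $e_j\F_p\Sigma_j\otimes_{\Sigma_j}V^{\otimes j}$ of (\ref{hom}). So its cofibre $W_j'$ has Poincar\'e series $w_j-b_j$.

In case (b), $p^e$ annihilates the integral homology of $Y^{\wedge j}$, and so that of $B_j$. Since $\beta_j^2=j\beta_j$, multiplication by $j$ on $\Lie_\Z(j)$ factors through $\Z\Sigma_j$. Hence multiplication by $j$ on the integral homology of $W_j(Y)$ factors through that of $Y^{\wedge j}$. So $jp^{2e}$ annihilates $H_*(W_j';\Z_p)$.

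In either case Lemma~\ref{cells} gives
$$
\sum_{j,n}\|\pi_nW_j'\|z^n\preceq C\sigma\sum_j(1+\log j)(w_j-b_j)
$$
for a constant $C$. This is negligible by Proposition~\ref{idem} and Lemma~\ref{count}(2). The assertion follows from (\ref{tower}).
\end{proof}

\section{On the groups $\pi_n(B_j)$}

In this section we assume, in addition to $(*)$:
\begin{enumerate}
\item[(Q)] every Milnor operation $Q_t$, $t\geq0$, is non-zero on $H^*(Y)$.
\end{enumerate}

\subsection{Free summands of tensor powers}
Let $\A(k)$ be the usual finite sub-Hopf algebras, whose union is $\A$. Write $a=1/\kappa_p$ and $a_k$ for the Poincar\'e series of $\A$ and $\A(k)$. By the Milnor basis \cite{Mi}, the roots of the polynomial $a_k$ lie on the unit circle. The algebra $\A(k)$ is self-injective, and its socle is spanned by a class $\omega$ of top degree \cite[Chapter 12]{Ma}.

Let $M$ be a bounded below $\A(k)$-module of finite type. Elements $x_\alpha$ such that the $\omega x_\alpha$ form a basis of $\omega M$ generate a free submodule. This submodule is injective, so it has a complement, which is annihilated by $\omega$. Let $\gamma(M)$ count the $x_\alpha$ by degree, and let $\nu(M)$ be the Poincar\'e series of the complement. Then $\gamma(M)$ is a shift of the series of $\omega M$, and $M$ has series $a_k\gamma(M)+\nu(M)$. So $\gamma$ and $\nu$ are additive on direct sums.

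\begin{lemma}\label{free}
For each $k$, the series $\sum_j\nu(H^*B_j)$ has radius of convergence greater than $\zeta$.
\end{lemma}
\begin{proof}
Put $M=\tilde H^*(Y)$. The primitives of $\A$ are spanned by the $Q_t$ and, for odd $p$, the operations $P^0_t$ dual to $\xi_t$. We have $Q_t=P^0_tQ_0-Q_0P^0_t$ \cite{Mi}, so each of these operations is non-zero on $M$.

Consider the matrix coefficients $\theta\mapsto\langle\theta x,v\rangle$, for $x\in M$ and $v\in V$, as elements of the dual Steenrod algebra $\A_*$. The primitives of $\A$ are dual to the indecomposables of $\A_*$, and lie in distinct degrees. So the matrix coefficients span the indecomposables, and hence generate $\A_*$ as an algebra. Therefore $\omega$ pairs non-trivially with a product of some number $J$ of them. Up to sign, such a product is a matrix coefficient of $M^{\otimes J}$. Thus $\omega M^{\otimes J}\neq0$, and
$$
M^{\otimes J}\cong\Sigma^s\A(k)\oplus M'
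$$
for some $s$. The Poincar\'e series $g=f^J-z^sa_k$ of $M'$ satisfies $g(\zeta)<1$.

The tensor product of a free module with any module is free. So for $j=qJ+r$, $0\leq r<J$, the module $M^{\otimes j}$ is the sum of a free module and $M'^{\otimes q}\otimes M^{\otimes r}$. Since $H^*B_j$ is a summand of $M^{\otimes j}$, we get $\nu(H^*B_j)\preceq g^qf^r$. Finally, $\sum_{q,r}g^qf^r$ converges at points slightly larger than $\zeta$.
\end{proof}

\subsection{Comparison with Eilenberg--Mac Lane spectra}
Let $s_{j,n}$ be the dimension of the image of the Hurewicz map $\pi_nB_j\to H_nB_j$. Let $t_{j,n}$ be the dimension of the space of classes in $H_nB_j$ annihilated by all Steenrod operations of positive degree.

\begin{prop}\label{stable}
The three sums $\sum_js_{j,n}$, $\sum_jt_{j,n}$ and $\sum_j\|\pi_nB_j\|$ are all asymptotic to $\kappa_p(\zeta)\zeta^{-n}/n$.
\end{prop}
\begin{proof}
Fix $k$. Put $\gamma_j=\gamma(H^*B_j)$ and $\nu_j=\nu(H^*B_j)$, and let $\gamma$ and $\nu$ be their sums over $j$. Then $\sum_jb_j=a_k\gamma+\nu$. By Proposition~\ref{idem} and Lemmas~\ref{free} and~\ref{count}(2),
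\begin{equation}\label{gamma}
n\zeta^n[z^n]\gamma\longrightarrow 1/a_k(\zeta),\qquad\langle\nu\rangle=0 .
\end{equation}
The number $t_{j,n}$ counts the $\A$-module generators of $H^*B_j$ in degree $n$, so
\begin{equation}\label{st}
s_{j,n}\leq t_{j,n}\leq[z^n](\gamma_j+\nu_j).
\end{equation}

The free generators $x_\alpha$ of $H^*B_j$ define a map
$$
\phi\colon B_j\longrightarrow K_j=\bigvee_\alpha\Sigma^{|x_\alpha|}H\F_p .
$$
Let $R_j$ be its fibre. The image of $\phi^*$ contains the free $\A(k)$-module on the $x_\alpha$. So the cokernel of $\phi^*$ has series $\preceq\nu_j$, and its kernel has series $\preceq(a-a_k)\gamma_j$. The homology of $R_j$ therefore has series
$$
\preceq r_j:=\nu_j+z^{-1}(a-a_k)\gamma_j .
$$
In case (b), $p^{e+1}$ annihilates the integral homology of $R_j$. Consider the exact sequence
$$
\pi_nR_j\longrightarrow\pi_nB_j\xrightarrow{\ \phi_*\ }\pi_nK_j\longrightarrow\pi_{n-1}R_j .
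$$
The map $\phi_*$ factors through the Hurewicz map, and $\pi_nK_j$ is an $\F_p$-space of dimension $[z^n]\gamma_j$. By Lemma~\ref{cells}, with a constant $b$ independent of $j$ and $k$,
\begin{equation}\label{sandwich}
[z^n](\gamma_j-z\sigma r_j)\leq s_{j,n}\leq\|\pi_nB_j\|\leq[z^n](\gamma_j+b\,\sigma r_j).
\end{equation}
By (\ref{gamma}) and Lemma~\ref{count}(2),
$$
\Bigl\langle\sigma\sum_jr_j\Bigr\rangle\leq\frac{\sigma(\zeta)}{\zeta}\cdot\frac{a(\zeta)-a_k(\zeta)}{a_k(\zeta)} .
$$
Sum (\ref{st}) and (\ref{sandwich}) over $j$, let $n\to\infty$, and then let $k\to\infty$. Since $a_k(\zeta)\to a(\zeta)=1/\kappa_p(\zeta)$, the result follows.
\end{proof}

\section{On the groups $\pi_{n+1}(\Sigma Y)$}

\subsection{Samelson products}
In this subsection only $(*)$ is assumed. By the Bott--Samelson theorem, $H_*(\Omega\Sigma Y)=\bigoplus_jV^{\otimes j}$ as an algebra, and the Steenrod operations preserve each summand. Let $I$ be the augmentation ideal. Let $\psi_j\colon Y^{\wedge j}\to\Omega\Sigma Y$ be the iterated Samelson product of the inclusion of $Y$, and let
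$$
\Psi_j\colon\Omega\Sigma Y^{\wedge j}\longrightarrow\Omega\Sigma Y
$$
be its multiplicative extension. Write $E_j\colon\pi_n(\Omega\Sigma Y^{\wedge j})\to\pi_n^s(Y^{\wedge j})$ for the stabilization.

\begin{lemma}\label{samelson}
Let $\alpha\in\pi_n(\Omega\Sigma Y^{\wedge j})$, and let $x\in V^{\otimes j}$ be the Hurewicz image of $E_j\alpha$. Then $h_n(\Psi_{j*}\alpha)\equiv\beta_jx \pmod{I^{j+1}}$.
\end{lemma}
\begin{proof}
We first show by induction that $\psi_{j*}\equiv\beta_j$ modulo $I^{j+1}$. Let $u$ lie in the image of $\psi_{j-1*}$ on reduced homology, and let $v\in V$. Since $\psi_{j-1}$ is a map of spaces, the reduced coproduct of $u$ lies in $I^{j-1}\otimes I^{j-1}$. That of $v$ lies in $I\otimes I$. So in the Hopf algebra formula for the commutator of $u$ and $v$, every term involving a reduced coproduct lies in $I^{j+1}$. The remaining terms give $[u,v]$.

The Hurewicz image of $\alpha$ lies in the tensor algebra on $V^{\otimes j}$ and has linear term $x$. The algebra map $\Psi_{j*}$ sends its other terms into $I^{2j}$.
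\end{proof}

The degree $n$ need not lie in the Freudenthal range of $Y^{\wedge j}$ for the weights $j$ that matter. The next lemma shows that almost all stable classes desuspend nevertheless.

\begin{lemma}\label{desusp}
The sequence
$$
\sum_{j\geq j_0}\Bigl(d(\coker E_j)+\sum_{i\geq2}[z^n]f^{ij}\Bigr)
$$
is exponentially small.
\end{lemma}
\begin{proof}
Let $0<z<\zeta$, so that $f(z)<1$. Apply (\ref{coker}) and Lemmas~\ref{cells} and~\ref{layers}(1) with $Z=Y^{\wedge j}$. The sum is at most
$$
2z^{-n}\sigma(z)\sum_{j\geq j_0}\sum_{i\geq2}i^{c+1}f(z)^{ij}=O\Bigl(\bigl(z^{-1}f(z)^{6/(5\mu)}\bigr)^n\Bigr).
$$
The expression in the inner brackets equals $\zeta^{-1}$ at $z=\zeta$, where its logarithmic derivative with respect to $\log z$ is $1/5$. Take $z$ slightly smaller than $\zeta$.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{main}
Let $Y$ satisfy $(*)$ and \textup{(Q)}. Then
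$$
d(\pi_{n+1}\Sigma Y)\sim\dim\im h_n\sim\dim S_n(Y)\sim\kappa_p(\zeta)\,\frac{\zeta^{-n}}{n},
$$
and $d(\ker h_n)=o(\zeta^{-n}/n)$. If $\tilde H_*(Y;\Z_p)$ has finite exponent, then also $\ell(\ker h_n)=o(\zeta^{-n}/n)$.
\end{theorem}
\begin{proof}
Put $T_n=\kappa_p(\zeta)\zeta^{-n}/n$ and $\pi=\pi_n\Omega\Sigma Y$. By Propositions~\ref{upper} and~\ref{stable},
\begin{equation}\label{up}
\|\pi\|\leq(1+o(1))T_n .
\end{equation}

\emph{The image.} Let $U_j\subseteq V^{\otimes j}$ be the image of $\pi_n^s(Y^{\wedge j})$, and let $U_j'\subseteq U_j$ be the image of $\im E_j$. The space $U_j$ is a $\Sigma_j$-module, and $e_j\in\beta_j\F_p\Sigma_j$. So $\beta_jU_j$ contains $e_jU_j$, which has dimension $s_{j,n}$. Hence
$$
\dim\beta_jU_j'\geq s_{j,n}-d(\coker E_j).
$$
Filter $\im h_n$ by the powers of $I$. By Lemma~\ref{samelson}, its $j$th graded piece contains $\beta_jU_j'$. Sum over $j\geq j_0$. The omitted numbers $s_{j,n}\leq[z^n]f^j$, $j<j_0$, have exponentially small sum by Lemma~\ref{count}(3). So Lemma~\ref{desusp} and Proposition~\ref{stable} give
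\begin{equation}\label{low}
\dim\im h_n\geq(1-o(1))T_n .
\end{equation}

\emph{The kernel.} Use size (a). Since $\dim\im h_n\leq d(\pi)$, inequalities (\ref{up}) and (\ref{low}) show that $d(\pi)\sim\dim\im h_n\sim T_n$ and $d(p\pi)=o(T_n)$. Therefore
$$
d(\ker h_n)\leq d(p\pi)+d(\pi)-\dim\im h_n=o(T_n).
$$
With size (b), the same two inequalities give $\ell(\ker h_n)=\ell(\pi)-\dim\im h_n=o(T_n)$.

\emph{The target.} Filter $S_n(Y)$ by the powers of $I$. The leading term of an element is annihilated by the Steenrod operations. It is also primitive for the coproduct in which $V$ is primitive. These primitives form the free restricted Lie algebra on $V$ \cite{MM}. Its weight $j$ part $L_j^{\mathrm{res}}$ is spanned by powers of standard bracketings of Lyndon words, so has series $\preceq\lambda_j+\delta_j\preceq w_j+\delta_j$. Moreover $L_j^{\mathrm{res}}$ contains $e_jV^{\otimes j}$. It follows that
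$$
\dim S_n(Y)\leq\sum_j\bigl(t_{j,n}+[z^n](w_j-b_j+\delta_j)\bigr)=(1+o(1))T_n
$$
by Propositions~\ref{idem} and~\ref{stable} and Lemma~\ref{layers}(2). With (\ref{low}), this finishes the proof.
\end{proof}

The hypothesis (Q) cannot be weakened.

\begin{theorem}\label{converse}
Let $Y$ satisfy $(*)$, and suppose that some $Q_t$ is zero on $H^*(Y)$. Then
$$
\limsup_{n\to\infty}n\zeta^n\ell(\ker h_n)>0 .
$$
\end{theorem}
\begin{proof}
We first prove the stable analogue. Let $u_{j,n}$ be the minimal number of generators of the Hurewicz kernel in $\pi_nB_j$. Put $u_j=\sum_nu_{j,n}z^n$ and $s_j=\sum_ns_{j,n}z^n$. Cohomology classes dual to a basis of the Hurewicz image give a map $\phi\colon B_j\to K$ to a wedge of mod $p$ Eilenberg--Mac Lane spectra. It is surjective on homotopy, and the homotopy of its fibre is the Hurewicz kernel. By the Postnikov tower, the cohomology of the fibre has series $\preceq au_j$. So $\coker\phi^*$ has series $\preceq au_j$, and $\ker\phi^*$ has series $\preceq zau_j$.

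The operation $Q_t$ is a derivation, so it is zero on $H^*B_j$. Hence $\ker\phi^*$ contains the result of applying $Q_t$ to each fundamental class of $K$. Writing $q$ for the degree of $Q_t$, we get $z^qs_j\preceq zau_j$, and
$$
b_j\preceq as_j+au_j\preceq(z^{1-q}a^2+a)u_j .
$$
By Proposition~\ref{idem} and Lemma~\ref{count}(2), $\langle\sum_ju_j\rangle>0$. By Lemmas~\ref{cells} and~\ref{count}(3), the sum of the $u_{j,n}$ over $j<j_0$ is exponentially small.

We now transfer these classes to $\Omega\Sigma Y$. Let $H_i\colon\Omega\Sigma Y\to\Omega^\infty\Sigma^\infty Y^{\wedge i}$ be the stable James--Hopf maps. On homotopy groups,
\begin{equation}\label{hopf}
H_i\Psi_j=0\quad(i<j),\qquad H_j\Psi_j=\beta_jE_j .
\end{equation}
Indeed, as a functor of $Y$, the source of $\Psi_j$ has trivial Goodwillie approximations in degrees less than $j$, and its $j$th approximation is $\Omega^\infty\Sigma^\infty Y^{\wedge j}$. The target of $H_i$ is $i$-excisive. This gives the first formula. It also shows that $H_j\Psi_j$ factors through a natural self-map of $\Omega^\infty\Sigma^\infty Y^{\wedge j}$, that is, through an element of $\Z\Sigma_j$ \cite{Go}. The integral homology of wedges of spheres identifies this element as $\beta_j$.

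Let $M_j$ be the Hurewicz kernel in $\pi_n^s(Y^{\wedge j})$, and $G_j$ that in $\pi_n(\Omega\Sigma Y^{\wedge j})$. Choose $\theta\in\Z_p\Sigma_j$ with $\beta_j\theta\equiv e_j$ modulo $p$. Then $\tilde e_j\beta_j\theta\tilde e_j$ is a unit in $\tilde e_j\Z_p\Sigma_j\tilde e_j$. So $\tilde e_j$ maps $\beta_jM_j$ onto $\tilde e_jM_j$, and $d(\beta_jM_j)\geq u_{j,n}$. Also
$$
d(M_j/E_jG_j)\leq d(\coker E_j)+\sum_{i\geq2}[z^n]f^{ij}.
$$
Filter $\ker h_n$ by the subgroups on which $H_1,\ldots,H_{j-1}$ vanish. Since $\Psi_{j*}G_j\subseteq\ker h_n$, formula (\ref{hopf}) shows that the $j$th quotient contains a copy of $\beta_jE_jG_j$. By Lemma~\ref{desusp}, $\ell(\ker h_n)$ is at least $\sum_{j\geq j_0}u_{j,n}$ minus an exponentially small term. The result follows.
\end{proof}

\subsection{Applications}
Condition (Q) is unchanged by suspension. It holds for $K(G,1)$ if some odd-dimensional class of $H^*(G)$ restricts non-trivially to a subgroup of order $p$. This is because each $Q_t$ is injective on $H^{\mathrm{odd}}(\Z/p)$.

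\begin{cor}\label{abelian}
Theorem~\ref{intro1} holds.
\end{cor}
\begin{proof}
The Poincar\'e series of $K(A,1)$ is $(1+z)^a(1-z)^{-d}$. The projection to the summand $\Z/p$ gives (Q) by the remark above. So Theorem~\ref{main} applies to $Y=\Sigma^{m-1}K(A,1)$. The number of cyclic factors of $\pi=\pi_{n+1}(\Sigma Y)$ other than $\Z/p$ is $d(p\pi)\leq d(\ker h_n)$. If $A$ is finite, the total length of these factors is at most $2\ell(p\pi)\leq2\ell(\ker h_n)$.
\end{proof}

\begin{cor}\label{finite}
Theorem~\ref{intro2} holds.
\end{cor}
\begin{proof}
The reduced integral homology of $G$ is annihilated by $|G|$, and has $p$-torsion because $p$ divides $|G|$. So $V$ is non-zero in two consecutive degrees. The ring $H^*(G)$ is finitely generated, so $f$ converges for $|z|<1$. Thus $(*)$ holds, and Theorems~\ref{main} and~\ref{converse} apply.
\end{proof}

If a finite abelian group has no summand $\Z/p$, then $Q_0$ is zero on its cohomology. So the summand in Theorem~\ref{intro1} is necessary for the Hurewicz map to be asymptotically injective.

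The remaining corollary concerns spaces whose low homotopy groups are computed in \cite{MW}.

\begin{cor}
Let $\varphi=(1+\sqrt5)/2$. Then
\begin{align*}
\log_2|\pi_{n+1}(\Sigma\RP^\infty)|\sim\log_2|\pi_{n+1}(\Sigma K(\Sigma_3,1))|&\sim\kappa_2(\tfrac12)\,\frac{2^n}{n},&\kappa_2(\tfrac12)&=0.43406\ldots,\\
\log_2|\pi_{n+1}(\Sigma^2\RP^\infty)|&\sim\kappa_2(\varphi^{-1})\,\frac{\varphi^n}{n},&\kappa_2(\varphi^{-1})&=0.2815\ldots,\\
\log_3|\pi_{n+1}(\Sigma K(A_4,1))|&\sim\kappa_3(\tfrac12)\,\frac{2^n}{n},&\kappa_3(\tfrac12)&=0.6060\ldots,
\end{align*}
where the orders are those of the integral homotopy groups.
\end{cor}
\begin{proof}
For $\Sigma^{m-1}\RP^\infty$ we have $f=z^m/(1-z)$.

The group $\Sigma_3$ has the mod $2$ cohomology of $\Z/2$. At $p=3$ it satisfies (Q), with $f=(z^3+z^4)/(1-z^4)$ and $\zeta^{-1}=1.35\ldots$. So the prime $2$ dominates.

The group $A_4$ has the mod $3$ cohomology of $\Z/3$. Its mod $2$ cohomology is the ring of invariants of a cyclic group of order $3$ in $\F_2[x,y]$. It contains $x^2+xy+y^2$, and
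\begin{equation}\label{klein}
Q_t(x^2+xy+y^2)=x^{2^{t+1}}y+xy^{2^{t+1}}\neq0 .
\end{equation}
Here $1+f=(1+z^3)/((1-z^2)(1-z^3))$ and $\zeta^{-1}=1.82\ldots$. So the prime $3$ dominates.
\end{proof}

\section{Relation to K-theory}

The suspension map $K_n(\Z)\to\pi_{n+1}(\Sigma K(SL(\Z),1))$ is an isomorphism for $n=2,3$ \cite[Section 5]{MW}. In high degrees the target is very much larger, and its $2$-primary part is again described by the Hurewicz map.

\begin{theorem}
Let $\zeta\in(0,1)$ be the root of
$$
\prod_{i\geq2}\frac1{1-z^i}\ \prod_{i\geq1}(1+z^{2i+1})=2,
$$
so that $\zeta^{-1}=2.01\ldots$. Then $\pi_{n+1}(\Sigma K(SL(\Z),1))_{(2)}$ is a sum of $(\kappa_2(\zeta)+o(1))\zeta^{-n}/n$ cyclic $\Z_{(2)}$-modules. All but $o(\zeta^{-n}/n)$ of them have order $2$.
\end{theorem}
\begin{proof}
The integral homology of $SL(\Z)$ is finitely generated in each degree. By \cite{AMNY},
$$
H^*(GL(\Z);\F_2)\cong\F_2[w_1,w_2,\ldots]\otimes\Lambda(u_3,u_5,\ldots).
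$$
Since $BGL(\Z)^+\simeq BSL(\Z)^+\times\RP^\infty$, the displayed product is the Poincar\'e series of $SL(\Z)$. Hence $(*)$ holds. The second Stiefel--Whitney class restricts to $x^2+xy+y^2$ on the diagonal subgroup of $SL_3(\Z)$. So (Q) holds by (\ref{klein}), and Theorem~\ref{main} applies.
\end{proof}

\end{document}
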